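\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\seg}[2]{[\![#1,#2]\!]}

\title{Universality of the Bouchaud--Georges law:\\
incompressible drifts with a weak Gaussian component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Brownian particle in a stationary divergence-free drift on $\R^d$ whose stream matrix has size at most $w^\gamma$ at scale $w$, where $0<\gamma<1$. We do not require this drift to be Gaussian, isotropic or mixing. We prove that adding an independent Gaussian drift with the same exponent and arbitrarily small amplitude forces the Bouchaud--Georges law, provided that $d>5-2\gamma$. Up to constants, the mean-squared displacement is then $t^{2/(2-\gamma)}$, the exit time from a ball of radius $R$ is $R^{2-\gamma}$, and the effective diffusivity with infra-red cut-off $L$ is $L^\gamma$. The proof is non-perturbative and rests on a forward-backward inequality for the annealed law. We also show, in every dimension, that a Gaussian incompressible drift leads to diffusive behavior only if its stream matrix is square-integrable.
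\end{abstract}

\section{Setting and statement of main result}\label{s:intro}

We study the passive tracer
\begin{equation}\label{e:sde}
\dif X_t=b(X_t)\,\dif t+\sqrt2\,\dif W_t,\qquad X_0=0,
\end{equation}
where $W$ is a standard Brownian motion in $\R^d$ and $b$ is an independent, stationary, divergence-free vector field. The expectation $\E$ and the norms $\|\cdot\|_p$ refer to both sources of randomness.

When the stream function of $b$ is the planar Gaussian free field, all scales contribute equally and $\E|X_t|^2$ grows like $t\sqrt{\ln t}$, see \cite{CMOW}. We are concerned with the supercritical case, in which scale $w$ contributes $w^\gamma$ to the stream matrix for some $\gamma\in(0,1)$. The prediction from physics \cite{BCGL,HK,BG} is that $|X_t|$ has order $t^\nu$, where
\[
\nu:=\frac1{2-\gamma}.
\]
This cannot be a consequence of the size of the drift alone. For example, a Gaussian shear flow with exponent $\gamma$ has mean-squared displacement of order $t^{1+\gamma}\gg t^{2\nu}$, as in \cite{MdM}. We will show that in high dimensions every such exception disappears under a weak random perturbation.

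\medskip

Fix an infra-red cut-off $L\in[1,\infty]$ and an amplitude $\epsilon>0$. Our drift has the form
\begin{equation}\label{e:b}
b=v+\epsilon g .
\end{equation}
Here $g$ is the centered stationary Gaussian field whose covariance has Fourier transform
\begin{equation}\label{e:g}
I(|k|\le1)\,\frac{|k|^2}{(|k|+L^{-1})^{d+2\gamma}}\Big(\mathrm{Id}-\frac{k\otimes k}{|k|^2}\Big).
\end{equation}
On $v$ we impose only an upper bound. We assume that there are smooth, jointly stationary, skew-symmetric matrix fields $\psi_w$, independent of $g$ and indexed by the dyadic scales $w\in[1,L]$, such that
\begin{equation}\label{e:v}
v=\sum_w\nabla\cdot\psi_w,\qquad
\Big\|\sup_{B_w}|\nabla^m\psi_w|\Big\|_p\le C_{m,p}\,w^{\gamma-m}\quad\text{for all }m\ge0,\ p<\infty .
\end{equation}
The fields $\psi_w$ may depend on one another in any way. No symmetry and no decay of correlations is assumed. Examples are $v=0$, shear flows, and sums of randomly translated periodic flows. The form \eqref{e:b} also covers every Gaussian drift, isotropic or not, whose spectral density is comparable to \eqref{e:g}.

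We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on $d,\gamma,\epsilon$, the constants in \eqref{e:v}, and the exponents of the norms involved. In particular, $C$ never depends on $L$. We write $A\sim B$ if $A\lesssim B\lesssim A$.

\begin{theorem}\label{t:main}
Let $d>5-2\gamma$. For every $t\ge1$, every $L\in[1,\infty]$ and every unit vector $\xi$,
\[
\E(\xi\cdot X_t)^2\sim t\,\min\{t^\nu,L\}^\gamma .
\]
In particular, $\E(\xi\cdot X_t)^2\sim t^{2/(2-\gamma)}$ when $L=\infty$.
\end{theorem}

For $L<\infty$ and an ergodic drift, the effective diffusivity $\lambda_L=\lim_{t\to\infty}\E(\xi\cdot X_t)^2/(2t)$ exists \cite[Chapter 11]{KLO}, and Theorem \ref{t:main} gives $\lambda_L\sim L^\gamma$.

The same scaling governs typical paths. Let $T_R$ be the first exit time of $X$ from the ball $B_R$.

\begin{theorem}\label{t:exit}
Let $d>5-2\gamma$. For every finite $R\in[1,L]$ and every $p<\infty$,
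\[
\Big\|\frac{T_R}{R^{2-\gamma}}\Big\|_p+\Big\|\frac{R^{2-\gamma}}{T_R}\Big\|_p\lesssim1
\qquad\text{and}\qquad
\E\int_0^\infty\dif t\,I(|X_t|\le R)\sim R^{2-\gamma}.
\]
If $L=\infty$, then almost surely $T_R=R^{2-\gamma}(\ln R)^{o(1)}$ as $R\to\infty$.
\end{theorem}

The condition $d>5-2\gamma$ allows all $\gamma\in(0,1)$ if $d\ge5$, and $\gamma>\frac12$ if $d=4$. Our argument does not reach $d=3$, for a reason explained in Section \ref{s:heur}. What we can determine in every dimension is exactly when a Gaussian drift ceases to be diffusive. The next statement does not use \eqref{e:b} and assumes nothing about the shape of the spectrum.

\begin{theorem}\label{t:criterion}
Let $d\ge2$, and let $b$ be a smooth, centered, stationary, divergence-free Gaussian field with matrix-valued spectral measure $\mathsf C(\dif k)$. If $\int|k|^{-2}\,\mathrm{tr}\,\mathsf C(\dif k)=\infty$, then
\[
\lim_{t\to\infty}\frac{\E|X_t|^2}{t}=\infty .
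\]
\end{theorem}

If the integral is finite, then $b$ has a square-integrable stationary stream matrix, and it is classical that $\E|X_t|^2/t$ is bounded \cite{Oel,KLO}.

\medskip

Section \ref{s:relwork} discusses earlier work, and Section \ref{s:heur} explains the mechanism of the proof. In Section \ref{s:fb} we bound additive functionals of $X$ by the cost $\Gamma$ of extending a given vector field from the path to a divergence-free field. An extension is constructed in Section \ref{s:constr} and estimated in Section \ref{s:est}. Section \ref{s:boot} turns this into bounds on the path. The three theorems are proved in Sections \ref{s:pf1}--\ref{s:pf3}.

\section{Related work}\label{s:relwork}

For drifts with a square-integrable stream matrix, homogenization goes back to \cite{Oel}; see also \cite{AM,KLO,KT}. In the critical case $\gamma=0$ and $d=2$, logarithmic super-diffusivity was established in \cite{TV}. The order $t\sqrt{\ln t}$ was obtained up to double logarithms in \cite{CHT} and up to constants in \cite{CMOW}. A quenched invariance principle was proved in \cite{ABK1}.

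The supercritical case is named in \cite{CMOW} as a further problem. The exponent $\nu$ comes from renormalization-group arguments \cite{BCGL,HK}, which are reviewed in \cite{BG}. Komorowski and Olla \cite{KO} proved algebraic super-diffusivity for Gaussian drifts, with upper and lower exponents that do not match.

The closest earlier result is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK2}. They establish the predicted exponent in all dimensions $d\ge2$, together with a regularity theory, when $\gamma$ is sufficiently small. Their proof is a renormalization argument for drifts with symmetry and independence properties, and $\gamma$ is its small parameter. Theorems \ref{t:main} and \ref{t:exit} need no small parameter and no such properties of $v$. In exchange, they need a Gaussian component and a higher dimension.

\smallskip

Several classical ideas enter our proofs. Lemma \ref{l:fb} is an annealed version of the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, written in the self-normalized form of \cite{PKL}. Inequality \eqref{e:cr} is the Cram\'er--Rao inequality, derived through the Hellinger distance as in \cite{IH}. Solving a divergence equation by superposing segments is Bogovski\u{\i}'s device \cite{Bo}; here the segments are selected so as to avoid the path. Lemma \ref{l:avg} is a form of the velocity averaging lemma of \cite{GLPS}. The test function used for Theorem \ref{t:criterion} is the first step of the resolvent method of \cite{LQSY,KO,TV}, which we combine with a weak convergence argument.

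\section{Heuristics: what a single path reveals about the drift}\label{s:heur}

The velocity at scale $w$ has size $w^{\gamma-1}$. In time $t$, the scales $w\ge t^\nu$ therefore move the particle by $O(t^\nu)$. The smaller scales are faster, and the task is to show that their effect averages out.

The contribution of scale $w$ to a coordinate of $X_t$ has the form $Y=\int_0^t\dif s\,(\nabla\cdot\phi)(X_s)$, where $\phi$ is a row of the stream matrix. The classical estimate is $\E Y^2\le2t\,\E|\phi|^2$, and it yields only $\E|X_t|^2\lesssim t^{1+\gamma}$. This estimate has a statistical meaning. Its right-hand side measures how well an observer of the path \emph{who knows $b$} can distinguish the drift $b$ from the compressible drift $b+\lambda\phi$.

An observer who does not know $b$ is in a worse position. If a divergence-free field $h$ agrees with $\phi$ on the path, then the perturbation $\lambda\phi$ can be attributed to a fluctuation $\lambda h$ of the Gaussian part of $b$. We will show that $Y$ is indeed controlled by the Cameron--Martin norm of any such $h$. The field $h$ may depend on the whole path, and $v$ plays no role in the estimate.

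To construct $h$, we have to carry away the sources $\nabla\cdot\phi$ without crossing the path. Suppose that the path has dimension $2-\gamma$ and traverses a ball of radius $w$ about $n$ times. It then meets about $n(w/r)^{2-\gamma}$ balls of radius $r$. Most straight segments miss all of these balls as soon as
\[
n(w/r)^{2-\gamma}\ll(w/r)^{d-1}.
\]
Prescribing $h$ on one small ball costs $(r/w)^{2-2\gamma}$ times as much as prescribing it on the large ball. For the largest permitted $r$, the total relative cost is
\[
n(w/r)^{\gamma}=n^\beta,\qquad\beta=\frac{d-3+2\gamma}{d-3+\gamma}.
\]
A path of extent $R$ has $n\lesssim(R/w)^{2-\gamma}$. This leads to $|Y|\lesssim w(R/w)^{\beta(2-\gamma)/2}$. The exponent is less than one exactly when $d>5-2\gamma$. In that case the extent of the path is bounded by a sublinear function of itself, and the estimate closes.

In $d=3$ one has $\beta=2$, and nothing is gained. One would need an additional argument showing that the path does not fill closed surfaces, and we do not have one.

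\section{A forward-backward inequality for the annealed law}\label{s:fb}

Write $g=(g'+g'')/\sqrt2$ with independent copies $g',g''$ of $g$. We let $\omega$ denote the collection of all the jointly stationary fields under consideration. It consists of the $\psi_w$, of $g'$ and $g''$, and possibly of independent auxiliary fields.

The Cameron--Martin space $\mathcal H$ of $\epsilon g''/\sqrt2$ consists of the divergence-free fields $h$ with Fourier support in the closed unit ball and finite norm
\begin{equation}\label{e:cm}
\|h\|_{\mathcal H}^2=c_d\,\epsilon^{-2}\int\dif k\,|k|^{-2}(|k|+L^{-1})^{d+2\gamma}|\mathcal Fh(k)|^2 .
\end{equation}
Its elements are smooth and bounded.

We call a smooth stationary vector field $\phi$ \emph{admissible at scale $w\in[1,L]$ with amplitude $A$} if it has the following two properties. First, either $(\phi,v,g')$ is independent of $g''$, or $(\phi,v,g'')$ is independent of $g'$. Second,
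\[
\Big\|\sup_{B_w}|\nabla^m\phi|\Big\|_p\lesssim Aw^{-m}\qquad\text{for all }m\le d+1,\ p<\infty .
\]
For such a field we set
\begin{equation}\label{e:YG}
Y_t(\phi):=\int_0^t\dif s\,(\nabla\cdot\phi)(X_s),\qquad
\Gamma_t(\phi):=\inf_{h\in\mathcal H}\Big(\|h\|_{\mathcal H}^2+\frac12\int_0^t\dif s\,|\phi-h|^2(X_s)\Big).
\end{equation}
The infimum is taken separately for each realization. It is measurable because $\mathcal H$ is separable.

The stream matrix of $g$ has spectral density $\lesssim I(|k|\le1)(|k|+L^{-1})^{-d-2\gamma}$. Split it into the shells $\frac1{2w}<|k|\le\frac1w$, and for $L<\infty$ assign all remaining frequencies to the largest dyadic $w\le L$. This shows that $g'$ and $g''$ have decompositions as in \eqref{e:v}. Consequently, each coordinate of $X_t-\sqrt2W_t$ is a sum of three series of the form
\begin{equation}\label{e:dec}
\sum_{w\le L}Y_t(\phi_w),\qquad\phi_w\text{ admissible at the dyadic scale $w$ with amplitude }w^\gamma .
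\end{equation}

\begin{lemma}\label{l:fb}
For every $t\ge0$, the pair $(\omega(X_t+\cdot),X_{t+\cdot}-X_t)$ has the same law as $(\omega,X)$. For every admissible $\phi$ and every $\lambda\in\R$,
\begin{equation}\label{e:fb}
\E\exp\big(\lambda Y_t(\phi)-2\lambda^2\Gamma_t(\phi)\big)\le1 .
\end{equation}
\end{lemma}

{\sc Proof of Lemma \ref{l:fb}.}
Let $\E_0$ be the reference expectation under which $X/\sqrt2$ is a standard Brownian motion on $[0,t]$, independent of $\omega$. For a smooth field $B$ put
\[
Q(B):=\frac12\int_0^tB(X_s)\circ\dif X_s-\frac14\int_0^t\dif s\,|B|^2(X_s).
\]
For almost every path, the Stratonovich integral is defined for all smooth $B$ at once and is linear in $B$; one may take the rough integral \cite{FH}. All our fields grow at most linearly. By Girsanov's theorem, the diffusion with drift $B$ thus has density
\begin{equation}\label{e:girs}
\exp\Big(Q(B)-\frac12\int_0^t\dif s\,(\nabla\cdot B)(X_s)\Big).
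\end{equation}

By stationarity of $\omega$, the reversal
\[
(\omega,X)\mapsto\big(\omega(X_t+\cdot),\,X_{t-\cdot}-X_t\big)
\]
preserves the reference measure. If $B$ is a stationary function of $\omega$, the reversal turns $Q(B)$ into $Q(-B)$. It leaves $Y:=Y_t(\phi)$ unchanged.

Since $\nabla\cdot b=0$, we obtain for bounded $F$
\[
\E F(\omega(X_t+\cdot))=\E_0F(\omega(X_t+\cdot))e^{Q(b)}=\E_0F(\omega)e^{Q(-b)}=\E F(\omega).
\]
Together with the Markov property, this proves the first assertion. The argument applies to any smooth stationary divergence-free drift of at most linear growth.

Next, integrate \eqref{e:girs} for $B=b+\lambda\phi$ and for $B=-b+\lambda\phi$, and apply the reversal in the second case. This gives
\begin{equation}\label{e:two}
\E_0\,e^{Q(b+\lambda\phi)-\lambda Y/2}=\E_0\,e^{Q(b-\lambda\phi)-\lambda Y/2}=1 .
\end{equation}
By symmetry we may assume that $(\phi,v,g')$ is independent of $g''$. Let $\E''$ denote integration over $g''$ alone, and set $\Phi_\lambda:=\E''e^{Q(b+\lambda\phi)}$.

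Freeze the path and $(\phi,v,g')$, and let $h\in\mathcal H$. If $\ell_h$ denotes the linear functional of $g''$ associated with $h$, the Cameron--Martin formula yields
\[
\Phi_{\pm\lambda}=\E''\exp\Big(Q\big(b\pm\lambda(\phi-h)\big)\pm\lambda\ell_h-\frac{\lambda^2}2\|h\|_{\mathcal H}^2\Big).
\]
We apply the Cauchy--Schwarz inequality to the product of these two expressions. All terms that are odd in $\lambda$ cancel, and we find
\[
\sqrt{\Phi_\lambda\Phi_{-\lambda}}\ge\Phi_0\exp\Big(-\frac{\lambda^2}4\int_0^t\dif s\,|\phi-h|^2(X_s)-\frac{\lambda^2}2\|h\|_{\mathcal H}^2\Big).
\]
Since the path is frozen, we may optimize over $h$:
\begin{equation}\label{e:aff}
\sqrt{\Phi_\lambda\Phi_{-\lambda}}\ge\Phi_0\,e^{-\lambda^2\Gamma_t(\phi)/2}.
\end{equation}
Now $\Phi_0$ is the density of the true law of $(X,\phi,v,g')$ with respect to the reference measure, and $Y$ and $\Gamma_t(\phi)$ are functions of these variables. By \eqref{e:aff}, the Cauchy--Schwarz inequality and \eqref{e:two},
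\[
\E\,e^{-\lambda Y/2-\lambda^2\Gamma_t(\phi)/2}\le\E_0\sqrt{\Phi_\lambda\Phi_{-\lambda}}\,e^{-\lambda Y/2}\le1 .
\]
Replacing $\lambda$ by $-2\lambda$ gives \eqref{e:fb}. \qed

\medskip

The cost $\Gamma$ provides both upper and lower bounds on fluctuations.

\begin{lemma}\label{l:mom}
Let $\phi$ be admissible, let $1\le p<q<\infty$, and regard a unit vector $\xi$ as a constant field. Then
\begin{align}
\E Y_t(\phi)^2&\le4\,\E\Gamma_t(\phi),\label{e:l2}\\
\|Y_t(\phi)\|_p&\lesssim\|\Gamma_t(\phi)^{1/2}\|_q,\label{e:lp}\\
t^2&\le\E\Gamma_t(\xi)\;\E(\xi\cdot X_t)^2.\label{e:cr}
\end{align}
\end{lemma}

{\sc Proof of Lemma \ref{l:mom}.}
We drop the arguments of $Y$ and $\Gamma$. Averaging \eqref{e:fb} over $\pm\lambda$ gives
\[
\frac{\lambda^2}2\E Y^2e^{-2\lambda^2\Gamma}\le\E(1-e^{-2\lambda^2\Gamma})\le2\lambda^2\E\Gamma,
\]
and \eqref{e:l2} follows as $\lambda\to0$.

By Markov's inequality, \eqref{e:fb} also implies $\Pb(|Y|\ge x,\ \Gamma\le y)\le2e^{-x^2/(8y)}$. Let $m:=\|\Gamma^{1/2}\|_q$ and choose $\delta>0$ with $q(1-\delta)>p$. Then
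\[
\Pb(|Y|\ge mx)\le2e^{-x^{2\delta}/8}+x^{-q(1-\delta)},
\]
which proves \eqref{e:lp}.

For $\phi=\xi$ we have $Y=0$, and $\Phi_{\pm\lambda}$ is the annealed density for the divergence-free drift $b\pm\lambda\xi$. Put $Z:=\xi\cdot X_t$. The first assertion of Lemma \ref{l:fb}, applied to these drifts, gives $\E_0Z(\Phi_\lambda-\Phi_{-\lambda})=2\lambda t$. By \eqref{e:aff},
\[
\E_0\big(\sqrt{\Phi_\lambda}-\sqrt{\Phi_{-\lambda}}\big)^2\le2\,\E(1-e^{-\lambda^2\Gamma/2})\le\lambda^2\E\Gamma .
\]
The Cauchy--Schwarz inequality therefore yields
\[
4t^2\le\E\Gamma\cdot2\,\E_0Z^2(\Phi_\lambda+\Phi_{-\lambda}).
\]
By Girsanov's theorem, $\E_0Z^2\Phi_\lambda=\E Z^2\exp(\lambda\xi\cdot W_t/\sqrt2-\lambda^2t/4)$. This tends to $\E Z^2$ as $\lambda\to0$, because $Z$ has all moments. Hence \eqref{e:cr} holds. \qed

\section{Construction of a divergence-free extension}\label{s:constr}

From here through Section \ref{s:pf2} we assume $d>5-2\gamma$, so that $d\ge4$. For $D\ge2-\gamma$ define
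\[
\beta:=\frac{d-3+2\gamma}{d-1-D},\qquad\alpha:=4-2\gamma-D\,\frac{d+1}{d-1},\qquad\sigma:=\frac d2+\gamma-1 .
\]
At $D=2-\gamma$ we have $\alpha=(2-\gamma)\frac{d-3}{d-1}>0$, and $\beta D<2$ is equivalent to $d>5-2\gamma$. We may thus fix $D\in(2-\gamma,2)$, and then $\theta$, such that
\begin{equation}\label{e:par}
\alpha>0,\qquad1<\beta<2,\qquad\frac{\beta D}2<\theta<1 .
\end{equation}

The construction is deterministic and takes place at unit scale. Its data are
\begin{itemize}
\item a vector field $\phi\in C_c^\infty(B_1)$ with $\|\phi\|_{C^{d+1}}\le1$;
\item a smallest resolution $r_0\in(0,1]$ and a number $n\ge1$;
\item a compact set $S\subset\R^d$ such that, for every $r\in[r_0,1]$, the set $S\cap B_4$ is covered by at most $nr^{-D}$ balls of radius $r$.
\end{itemize}
Put $f:=\nabla\cdot\phi$. We look for a field $q$ that has divergence $f$ and almost vanishes near $S$. The extension will be $h:=\phi-q$.

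\medskip

We first determine at which resolution a point can be drained. For $x\in B_1$ and $r\in[r_0,1]$ let
\[
V_r(x):=\{y\in B_1:\ \mathrm{dist}([x,y],S)>3r\},\qquad
E_r:=\{x\in B_1:\ |V_r(x)|<\tfrac34|B_1|\}.
\]
The sets $E_r$ increase with $r$. Let $x_i$ be the centers of the covering balls of radius $r$. If $y\notin V_r(x)$, then $[x,y]$ passes within distance $4r$ of some $x_i$. Hence
\[
|B_1\setminus V_r(x)|\lesssim\sum_i\frac{r^{d-1}}{|x-x_i|^{d-1}} .
\]
Integrating over $x\in E_r$ and using $\int_E\dif x\,|x|^{1-d}\lesssim|E|^{1/d}$, we obtain $|E_r|\lesssim nr^{d-1-D}|E_r|^{1/d}$. For a suitable $C_0=C_0(d)\ge1$, this says that
\begin{equation}\label{e:rho}
|E_r|\le\rho_r^d,\qquad\text{where}\quad\rho_r:=\big(C_0\,n\,r^{d-1-D}\big)^{\frac1{d-1}} .
\end{equation}
Note that $\rho_r\ge r$ for $r\le1$, and that $\rho_r/r$ is decreasing.

Fix $c_0\in(0,\frac12]$ with $c_0^d\le\frac12|B_1|$. If $\rho_{r_0}>c_0$, we simply take $h:=0$.

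Otherwise, let $r$ range over $r_0,2r_0,4r_0,\dots,r_*$, where $r_*$ is the largest number of this form with $\rho_{r_*}\le c_0$. Then
\begin{equation}\label{e:rstar}
\rho_{r_*}\sim1,\qquad r_*\sim n^{-\frac1{d-1-D}},\qquad r_*\le\tfrac12 .
\end{equation}
For $x\in B_1$, let $r(x)$ be the largest of these $r$ with $x\notin E_r$, and let $r(x):=r_0$ if there is none. Put $A_r:=\{x:r(x)=r\}$. For $r<r_*$ we have $\bigcup_{r'\le r}A_{r'}=E_{2r}$. Together with \eqref{e:rstar}, this gives
\begin{equation}\label{e:Ar}
\Big|\bigcup_{r'\le r}A_{r'}\Big|\lesssim\rho_r^d\qquad\text{for all }r\le r_* .
\end{equation}

We drain all sources into the common set $Z:=B_1\setminus E_{r_*}$, which satisfies $|Z|\ge\frac12|B_1|$. For $x\in B_1$ and $z\in Z$, let
\[
V(x,z):=\begin{cases}V_{r(x)}(x)\cap V_{r_*}(z)&\text{if }x\notin E_{r_0},\\ V_{r_*}(z)&\text{if }x\in E_{r_0}.\end{cases}
\]
In both cases $|V(x,z)|\ge\frac12|B_1|$. Let $\seg xy$ be the unit tangent of the segment from $x$ to $y$ times its length measure, so that $\nabla\cdot\seg xy=\delta_x-\delta_y$. Define
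\begin{equation}\label{e:J}
J_r:=\int_{A_r}\dif x\,f(x)\int_Z\frac{\dif z}{|Z|}\int_{V(x,z)}\frac{\dif y}{|V(x,z)|}\,\big(\seg xy+\seg yz\big).
\end{equation}
Its divergence is
\[
F_r:=\nabla\cdot J_r=f\,1_{A_r}-\frac{1_Z}{|Z|}\int_{A_r}f .
\]
Since $\int f=0$, we have $\sum_rF_r=f$.

Finally we thicken the segments. Let $\eta\in C_c^\infty(B_1)$ be radial and nonnegative with integral one, and put $\eta_r:=r^{-d}\eta(\cdot/r)$. By Newton's theorem, $K_r:=\nabla\Delta^{-1}(\delta_0-\eta_r)$ is supported in $B_r$ and satisfies $|K_r(x)|\lesssim|x|^{1-d}$. Set
\begin{equation}\label{e:q}
q_r:=\eta_r*J_r+K_r*F_r,\qquad h:=\phi-\sum_rq_r .
\end{equation}

\begin{lemma}\label{l:constr}
The field $h$ is divergence-free and supported in $B_2$. For $r>r_0$, the field $q_r$ vanishes at all points whose distance from $S$ is less than $2r$.
\end{lemma}

{\sc Proof of Lemma \ref{l:constr}.}
We have $\nabla\cdot q_r=F_r$, and thus $\nabla\cdot h=f-\sum_rF_r=0$. Both $J_r$ and $F_r$ vanish outside $B_1$, which gives the statement on the support of $h$. For $r>r_0$, every segment in \eqref{e:J}, including its endpoints, stays at distance more than $3r$ from $S$. The kernels $\eta_r$ and $K_r$ enlarge supports by at most $r$. \qed

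\section{Estimate of the extension cost $\Gamma$}\label{s:est}

The segments in \eqref{e:J} point in many different directions, and this yields half a derivative.

\begin{lemma}\label{l:avg}
Let $A\subset B_1$ with $|A|\lesssim\rho^d$, where $\rho\le1$. Let $F$ be measurable on $B_1\times B_1$ with $|F(x,y)|\le1_A(x)$. Then $J:=\iint\dif x\,\dif y\,F(x,y)\seg xy$ satisfies
\[
\|J\|_{L^\infty}\lesssim\rho,\qquad\|J\|_{\dot H^{1/2}}\lesssim\rho^{\frac{d+1}2}\ln\frac2\rho .
\]
\end{lemma}

{\sc Proof of Lemma \ref{l:avg}.}
Extend $F$ by zero and write $y=x+se$ with $e\in\mathbb S^{d-1}$. Then
\[
J(x)=\int_{\mathbb S^{d-1}}\dif e\;e\int_0^\infty\dif t\,m(x-te,e,t),\qquad
m(x,e,t):=\int_t^\infty\dif s\,s^{d-1}F(x,x+se).
\]
Here $|m|+|\partial_tm|\lesssim1_A(x)$, and $m=0$ for $t\ge2$. In particular $|J(x)|\lesssim\int_A\dif x'\,|x-x'|^{1-d}\lesssim\rho$.

Choose $\chi\in C_c^\infty((\frac12,2))$ with $\sum_\ell\chi(t/\ell)=1$ for $t>0$, where $\ell\in2^{\mathbb Z}$. Then $J=\sum_{\ell\le2}J^\ell$, where
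\[
J^\ell:=\int\dif e\;e\,G_\ell(\cdot,e),\qquad G_\ell(x,e):=\int\dif t\,\chi(t/\ell)\,m(x-te,e,t).
\]
In the sense of distributions, $e\cdot\nabla G_\ell$ is given by the same integral with $\chi m$ replaced by its partial derivative in $t$. Hence
\[
|G_\ell|+\ell\,|e\cdot\nabla G_\ell|\lesssim\int_0^{2\ell}\dif t\,1_A(x-te).
\]
Squaring and passing back from polar coordinates, we get
\[
\iint\dif x\,\dif e\,\big(|G_\ell|^2+\ell^2|e\cdot\nabla G_\ell|^2\big)
\lesssim\ell\int_A\dif x\int_A\dif x'\,\frac{I(|x-x'|\le2\ell)}{|x-x'|^{d-1}}\lesssim\ell\,\rho^d\min\{\ell,\rho\}.
\]
Since $\int\dif e\,(1+\ell^2(e\cdot k)^2)^{-1}\lesssim(\ell|k|)^{-1}$, the Cauchy--Schwarz inequality in $e$ gives
\[
|k|\,|\mathcal FJ^\ell(k)|^2\lesssim\frac1\ell\int\dif e\,\big(1+\ell^2(e\cdot k)^2\big)|\mathcal FG_\ell(k,e)|^2 .
\]
By Plancherel's identity, $\|J^\ell\|_{\dot H^{1/2}}^2\lesssim\rho^d\min\{\ell,\rho\}$. It remains to sum the square roots over $\ell\le2$. \qed

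\medskip

Elements of $\mathcal H$ are band-limited, so one more convolution is needed. Fix a real Schwartz function $\zeta$ with integral one whose Fourier transform is supported in $B_1$, and put $\zeta_r:=r^{-d}\zeta(\cdot/r)$.

\begin{lemma}\label{l:local}
The field $h$ of Section \ref{s:constr} satisfies
\begin{align}
\|h\|_{H^\sigma}^2&\lesssim n^\beta,\label{e:sob}\\
|\phi-\zeta_{r_0}*h|^2(x)&\lesssim r_0^{D+2\gamma-2}\,n^{\beta-1}\,(1+|x|)^{-2(d+3)}\qquad\text{for }x\in S.\label{e:mis}
\end{align}
\end{lemma}

{\sc Proof of Lemma \ref{l:local}.}
We start with \eqref{e:sob}, for which we may assume $\rho_{r_0}\le c_0$. Lemma \ref{l:avg} applies to the segments $\seg xy$ in \eqref{e:J} with $A=A_r$. After integration over $x$, it applies to the segments $\seg yz$ with $A=B_1$ and a prefactor $\lesssim\rho_r^d$. Therefore
\begin{equation}\label{e:Jr}
\|J_r\|_{L^\infty}\lesssim\rho_r,\qquad\|\eta_r*J_r\|_{\dot H^\sigma}^2\lesssim r^{1-2\sigma}\rho_r^{d+1}\ln^2\frac2{\rho_r}.
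\end{equation}
We sum the remaining terms of \eqref{e:q} by parts:
\[
\sum_rK_r*F_r=K_{r_*}*f-\sum_{r<r_*}(K_{2r}-K_r)*\sum_{r'\le r}F_{r'} .
\]
The fields $\phi$ and $K_{r_*}*f$ are bounded in $\dot H^\sigma$. Moreover $K_{2r}-K_r=r^{1-d}(K_2-K_1)(\cdot/r)$, where $K_2-K_1$ is smooth and compactly supported. By \eqref{e:Ar} and $r\le\rho_r$, the squared $\dot H^\sigma$-norm of the term with index $r$ is
\[
\lesssim r^{2-2\sigma}\rho_r^d\le r^{1-2\sigma}\rho_r^{d+1}.
\]
Since $2\sigma-1=d-3+2\gamma$, we infer from \eqref{e:rho} and \eqref{e:rstar} that
\[
r^{1-2\sigma}\rho_r^{d+1}\sim r_*^{1-2\sigma}\Big(\frac r{r_*}\Big)^\alpha\sim n^\beta\Big(\frac r{r_*}\Big)^\alpha,
\qquad\ln\frac2{\rho_r}\lesssim1+\ln\frac{r_*}r .
\]
As $\alpha>0$, the triangle inequality gives $\|h\|_{\dot H^\sigma}^2\lesssim n^\beta$. This implies \eqref{e:sob}, because $h$ is supported in $B_2$.

\smallskip

We turn to \eqref{e:mis}. With $\mu:=\min\{1,\rho_{r_0}\}\ge r_0$, we claim that
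\begin{equation}\label{e:mu}
|\phi-\zeta_{r_0}*h|(x)\lesssim\mu\,(1+|x|)^{-d-3}\qquad\text{for }x\in S.
\end{equation}
This is clear if $\rho_{r_0}>c_0$. Otherwise, \eqref{e:Jr} and $|F_r|\lesssim1_{A_r}+\rho_r^d$ give $|q_r|\lesssim\rho_r$. In particular $|h|\lesssim1$, so for $|x|\ge3$ the claim follows from the decay of $\zeta$. For any $x\in S$, Lemma \ref{l:constr} and the decay of $\zeta$ yield
\[
|\phi-\zeta_{r_0}*h|(x)\le|\phi-\zeta_{r_0}*\phi|(x)+\sum_r|\zeta_{r_0}*q_r|(x)
\lesssim r_0+\sum_r\rho_r\Big(\frac{r_0}r\Big)^2\lesssim\rho_{r_0}.
\]
This proves \eqref{e:mu}.

Let $\kappa:=D+2\gamma-2>0$ and $\bar r:=n^{-1/(d-1-D)}$, so that $n^{\beta-1}=\bar r^{-\kappa}$. By \eqref{e:rho} and the identity $2-\frac{2D}{d-1}=\kappa+\alpha$,
\[
\mu^2\sim\min\{1,r_0/\bar r\}^{\kappa+\alpha}\le(r_0/\bar r)^\kappa=r_0^\kappa\,n^{\beta-1}.
\]
Thus \eqref{e:mu} implies \eqref{e:mis}. \qed

\medskip

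We now return to the path. Let $\phi$ be admissible at scale $w$ with amplitude $A$. With $\theta':=\theta-\frac{\beta D}2\in(0,1)$, define
\[
a(x):=\sup_{y\in\R^d}\Big(1+\frac{|x-y|}w\Big)^{-\theta'}\sum_{m\le d+1}w^m|\nabla^m\phi(y)| .
\]
This field is stationary. By a union bound over balls of radius $w$ and by the triangle inequality, it satisfies
\begin{equation}\label{e:a}
\|a(0)\|_p\lesssim A\quad\text{for all }p<\infty,\qquad a(x')\le\Big(1+\frac{|x-x'|}w\Big)^{\theta'}a(x).
\end{equation}
We call a closed time interval $I$ a \emph{$w$-step} if
\begin{equation}\label{e:step}
|I|\le w^D\qquad\text{and}\qquad|X_s-X_{s'}|\le1+w\Big(\frac{|s-s'|}{|I|}\Big)^{1/D}\quad\text{for }s,s'\in I .
\end{equation}
In particular, $X(I)$ then has diameter at most $2w$.

\begin{lemma}\label{l:cost}
Suppose that $[0,t]$ is divided into finitely many $w$-steps. For $z\in\frac wd\mathbb Z^d$, let $n_z$ be the number of these steps during which $X$ meets $B_{4w}(z)$. Then
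\begin{equation}\label{e:cost}
\Gamma_t(\phi)\lesssim w^{2-2\gamma}\sum_za(z)^2\,n_z^\beta .
\end{equation}
\end{lemma}

{\sc Proof of Lemma \ref{l:cost}.}
By a partition of unity we may write $\phi=C\sum_za(z)\phi_z(\frac{\cdot-z}w)$, where $\phi_z\in C_c^\infty(B_1)$ and $\|\phi_z\|_{C^{d+1}}\le1$. The terms with $n_z=0$ vanish on the path, and we discard them.

Set $r_0:=1/w$. For $r\in[r_0,1]$, cut a step into $\lceil r^{-D}\rceil$ equal parts. By \eqref{e:step}, the image of each part has diameter at most $2wr$. Hence $\phi_z$ and $S=w^{-1}(X([0,t])-z)$ satisfy the assumptions of Section \ref{s:constr} with $n\sim n_z$. Let $h_z$ be the resulting field, and put
\[
H:=C\sum_za(z)\,h_z(\cdot-z/w),\qquad h:=(\zeta_{r_0}*H)(\cdot/w).
\]
The field $h$ is divergence-free and has Fourier support in the unit ball. By \eqref{e:cm}, scaling and $w\le L$,
\[
\|h\|_{\mathcal H}^2\lesssim w^{2-2\gamma}\big(\|H\|_{H^\sigma}^2+\|H\|_{\dot H^{-1}}^2\big).
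\]

The supports of the summands of $H$ have bounded overlap. Therefore $\|H\|_{H^\sigma}^2\lesssim\sum_za(z)^2\|h_z\|_{H^\sigma}^2$. Indeed, the map that multiplies a sequence of functions by translates of a fixed cut-off and adds them is bounded from $\ell^2(H^m)$ to $H^m$ for integer $m\ge0$, and hence for $m=\sigma$ by interpolation.

Each $h_z$ has integral zero, being divergence-free with compact support. By duality and Poincar\'e's inequality, $\|H\|_{\dot H^{-1}}^2\lesssim\sum_za(z)^2\|h_z\|_{L^2}^2$. In view of \eqref{e:sob}, $\|h\|_{\mathcal H}^2$ is thus bounded by the right-hand side of \eqref{e:cost}.

It remains to treat the second term in the definition \eqref{e:YG} of $\Gamma_t$. The path spends time at most $n_{z'}w^D$ in $B_w(z')$. Write $k_{zz'}:=(1+|z-z'|/w)^{-d-3}$. By \eqref{e:mis} and the Cauchy--Schwarz inequality,
\[
\int_0^t\dif s\,|\phi-h|^2(X_s)\lesssim w^{2-2\gamma}\sum_{z,z'}k_{zz'}\,a(z)^2\,n_z^{\beta-1}n_{z'} .
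\]
We conclude with $n_z^{\beta-1}n_{z'}\le n_z^\beta+n_{z'}^\beta$ and the second item of \eqref{e:a}. \qed

\section{Estimate of the path}\label{s:boot}

For $t\ge1$, let $\Lambda_t$ be the smallest number $\Lambda\ge1$ such that
\[
|X_s-X_{s'}|\le1+\Lambda|s-s'|^{1/D}\qquad\text{for }s,s'\in[0,t],
\]
and put $R_t:=\Lambda_tt^{1/D}$. Then $\sup_{s\le t}|X_s|\le2R_t$. Moreover, for every $w\ge1$,
\begin{equation}\label{e:cut}
[0,t]\text{ is a union of }\lceil(R_t/w)^D\rceil\text{ consecutive $w$-steps of equal length.}
\end{equation}

\begin{lemma}\label{l:boot}
Let $t\ge1$ and $p<\infty$, and let $\phi$ be admissible at scale $w$ with amplitude $A$. Then
\begin{equation}\label{e:boot}
\|R_t\|_p\lesssim t^\nu,\qquad\|Y_t(\phi)\|_p\lesssim Aw^{1-\gamma}\Big(1+\frac{t^\nu}w\Big)^\theta .
\end{equation}
\end{lemma}

{\sc Proof of Lemma \ref{l:boot}.}
Since $D>2-\gamma$, we may take $p$ so large that $\nu-\frac1D>\frac1p$. By Lemma \ref{l:fb}, $X$ has stationary increments, and $\|X_s\|_q\lesssim\sqrt s+s$ for all $q<\infty$. For fixed $T\ge1$, the quantity
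\[
M:=1+\sup_{1\le t\le T}t^{-\nu}\|X_t\|_p
\]
is therefore finite. We will bound it independently of $T$.

\smallskip

We first show by chaining that
\begin{equation}\label{e:chain}
\|R_t\|_p\lesssim Mt^\nu\qquad\text{for }1\le t\le T .
\end{equation}
Let $U_i$ be the $\frac14$-H\"older constant of $X$ on $[i,i+2]$. By Kolmogorov's criterion, all moments of $U_i$ are $\lesssim1$. Let $\Delta_j$ be the largest increment of $X$ over an interval $[i2^j,(i+1)2^j]\subset[0,t]$. Then $\|\Delta_j\|_p\le(t2^{-j})^{1/p}M2^{j\nu}$.

For time lags $u\le1$ we use $U_iu^{1/4}\le1+U_i^{4/D}u^{1/D}$. A longer interval consists of two fractional end pieces and at most two dyadic intervals of each length $2^j\ge1$. Hence
\[
\Lambda_t\lesssim1+\max_{i\le t}U_i^{4/D}+\sum_{1\le2^j\le t}2^{-j/D}\Delta_j .
\]
By our choice of $p$, this gives $\|\Lambda_t\|_p\lesssim Mt^{\nu-1/D}$, which is \eqref{e:chain}.

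\smallskip

Next we apply Lemma \ref{l:cost} to the steps \eqref{e:cut}. We have $\sum_zn_z\lesssim(1+R_t/w)^D$, and $n_z=0$ unless $|z|\le2R_t+4w$. By $\beta\ge1$ and \eqref{e:a},
\[
\Gamma_t(\phi)^{1/2}\lesssim w^{1-\gamma}\,a(0)\Big(1+\frac{R_t}w\Big)^\theta .
\]
Choose $q\in(p,p/\theta)$. By \eqref{e:lp}, H\"older's inequality and \eqref{e:chain},
\begin{equation}\label{e:YM}
\|Y_t(\phi)\|_p\lesssim Aw^{1-\gamma}M^\theta\Big(1+\frac{t^\nu}w\Big)^\theta\qquad\text{for }1\le t\le T .
\end{equation}

We insert this into \eqref{e:dec} for $w\le t^\nu$. For $w>t^\nu$ we use instead that $\|Y_t(\phi_w)\|_p\lesssim tw^{\gamma-1}$, by stationarity. The result is
\[
\|X_t\|_p\lesssim\sqrt t+M^\theta\sum_{w\le t^\nu}w^{1-\theta}t^{\nu\theta}+\sum_{w>t^\nu}tw^{\gamma-1}\lesssim M^\theta t^\nu .
\]
Thus $M\lesssim M^\theta$, and $M\lesssim1$ because $\theta<1$. Now \eqref{e:chain} and \eqref{e:YM} turn into \eqref{e:boot}. \qed

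\medskip

The preceding proof allows all the steps to occur in the same ball. For long times we need to know that they do not. This follows by applying the same inequality to a field that counts self-intersections.

\begin{lemma}\label{l:long}
Let $\phi$ be admissible at scale $w$ with amplitude $A$. Then
\begin{align}
\E\Gamma_t(\phi)&\lesssim A^2w^{-\gamma}\,t\qquad\text{for }t\ge w^{2-\gamma},\label{e:long}\\
\int_0^\infty\dif s\,\Pb(|X_s|\le w)&\lesssim w^{2-\gamma}.\label{e:green}
\end{align}
\end{lemma}

{\sc Proof of Lemma \ref{l:long}.}
Put $\tau:=w^{2-\gamma}$. Since $\Gamma_t$ is non-decreasing in $t$, we may assume that $t=m\tau$ with $m\in\mathbb N$. We divide each block $[i\tau,(i+1)\tau]$ into $N_i$ equal $w$-steps as in \eqref{e:cut}. By Lemmas \ref{l:fb} and \ref{l:boot}, all moments of $N_i$ are $\lesssim1$. The same then holds for
\[
P(s):=N_i\big(1+a(X_s)/A\big)^2,\qquad s\in[i\tau,(i+1)\tau).
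\]
For $z\in\frac wd\mathbb Z^d$ consider the measure $\pi_z(\dif s):=\tau^{-1}I(|X_s-z|\le6w)\,\dif s$ on $[0,t]$, and let
\[
\Xi:=\sum_z\pi_z([0,t])^2 .
\]
Note that $\Xi\lesssim m^2$, so $\E\Xi$ is finite.

A step that is counted in $n_z$ stays within distance $6w$ of $z$. With \eqref{e:a} and $\beta\ge1$, this implies $a(z)^2n_z^\beta\lesssim A^2(\int P\,\dif\pi_z)^\beta$. Set $q:=\beta/(2-\beta)>1$. We apply H\"older's inequality first in $s$ and then in $z$:
\[
\sum_z\Big(\int P\,\dif\pi_z\Big)^\beta
\le\sum_z\pi_z([0,t])^{2(\beta-1)}\Big(\int P^q\dif\pi_z\Big)^{2-\beta}
\le\Xi^{\beta-1}\Big(\sum_z\int P^q\dif\pi_z\Big)^{2-\beta}.
\]
The last sum has expectation $\lesssim m$. By Lemma \ref{l:cost} and H\"older's inequality in probability,
\begin{equation}\label{e:GXi}
\E\Gamma_t(\phi)\lesssim A^2w^{2-2\gamma}\,(\E\Xi)^{\beta-1}m^{2-\beta}.
\end{equation}

To estimate $\E\Xi$, let $f$ be an auxiliary centered Gaussian field with covariance $e^{-|x-y|^2/w^2}$, independent of everything else. Since $d\ge3$, the field $\tilde\phi:=\nabla\Delta^{-1}f$ is stationary. By scaling, it is admissible at scale $w$ with amplitude $w$. Using \eqref{e:l2} and \eqref{e:GXi} for $\tilde\phi$, we find
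\[
\tau^2\,\E\Xi\lesssim\E\int_0^t\!\!\int_0^t\dif s\,\dif s'\,e^{-|X_s-X_{s'}|^2/w^2}=\E Y_t(\tilde\phi)^2\lesssim\tau^2(\E\Xi)^{\beta-1}m^{2-\beta}.
\]
Since $\beta<2$, it follows that $\E\Xi\lesssim m$. Inserting this into \eqref{e:GXi} gives \eqref{e:long}.

Finally, by stationarity of the increments,
\[
t\int_0^{t/2}\dif s\,\Pb(|X_s|\le w)\le\E\int_0^t\!\!\int_0^t\dif s\,\dif s'\,I(|X_s-X_{s'}|\le w)\le\tau^2\,\E\Xi\lesssim\tau t .
\]
Letting $m\to\infty$ yields \eqref{e:green}. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:pf1}

For $t\le L^{2-\gamma}$, the upper bound is contained in \eqref{e:boot}, because $2\nu=1+\gamma\nu$. For $t\ge L^{2-\gamma}$, we apply \eqref{e:l2} and \eqref{e:long} to each term of \eqref{e:dec}:
\[
\|X_t\|_2\lesssim\sqrt t+\sum_{w\le L}\sqrt{t\,w^\gamma}\lesssim\sqrt{t\,L^\gamma}.
\]

For the lower bound let $w:=\min\{t^\nu,L\}$. The constant field $\xi$ is admissible at this scale with amplitude one. Hence \eqref{e:long} gives $\E\Gamma_t(\xi)\lesssim tw^{-\gamma}$, and \eqref{e:cr} gives $\E(\xi\cdot X_t)^2\gtrsim tw^\gamma$. \qed

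\section{Proof of Theorem \ref{t:exit}}\label{s:pf2}

We first rule out an early exit. Let $t=\delta R^{2-\gamma}$ with $\delta\le1$. The norm $\|\sup_{s\le t}|X_s|\|_p$ is $\lesssim t^\nu$ for $t\ge1$, by \eqref{e:boot}. For $t\le1$ it is $\lesssim\sqrt t$, by \eqref{e:sde} and stationarity. In both cases it is $\lesssim\sqrt\delta\,R$. Therefore
\begin{equation}\label{e:early}
\Pb(T_R\le\delta R^{2-\gamma})\lesssim\delta^{p/2}.
\end{equation}

To rule out a late exit, let $\vartheta$ be uniform on $[-\pi,\pi]$ and independent of everything else. The field
\[
\phi(x):=2R\sin\Big(\frac{x_1}{2R}+\vartheta\Big)e_1
\]
is admissible at scale $R$ with amplitude $R$. Let $t=mR^{2-\gamma}$ with $m\ge1$. On the event $\{T_R>t,\ |\vartheta|\le\frac12\}$ we have $\nabla\cdot\phi\ge\cos1\ge\frac12$ along the path, and thus $Y_t(\phi)\ge t/2$. On the other hand, \eqref{e:boot} gives $\|Y_t(\phi)\|_p\lesssim R^{2-\gamma}m^{\nu\theta}$. By independence of $\vartheta$ and Markov's inequality,
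\begin{equation}\label{e:late}
\Pb(T_R>mR^{2-\gamma})\lesssim m^{-p(1-\nu\theta)}.
\end{equation}

Since $\nu\theta<1$ and $p$ is arbitrary, \eqref{e:early} and \eqref{e:late} give the moment bounds. The expected occupation time of $B_R$ is at least $\E T_R\gtrsim R^{2-\gamma}$, and the matching upper bound is \eqref{e:green}.

Finally let $L=\infty$ and $\delta>0$. By the moment bounds and the Borel--Cantelli lemma, almost surely $j^{-\delta}\le2^{-j(2-\gamma)}T_{2^j}\le j^\delta$ for all large $j$. The last assertion follows because $T_R$ is monotone in $R$. \qed

\section{Proof of Theorem \ref{t:criterion}}\label{s:pf3}

Suppose to the contrary that $\E|X_T|^2\le CT$ along a sequence $T\to\infty$. We first construct correctors of finite energy.

Let $u(t,x)$ be the mean displacement after time $t$, given $b$, of the diffusion started at $x$. This field is stationary and solves
\[
\partial_tu=\Delta u+b\cdot\nabla u+b,\qquad u(0,\cdot)=0 .
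\]
The process $X_s+u(T-s,X_s)$ is a martingale on $[0,T]$. Computing its quadratic variation and using the first assertion of Lemma \ref{l:fb}, we get (cf.\ \cite[Section 9]{CMOW})
\[
\E|X_T|^2=\E|u(T)|^2+2\int_0^T\dif t\,\E|\mathrm{Id}+\nabla u(t)|^2 .
\]
Hence $\bar u_T:=\frac1T\int_0^T\dif t\,u(t)$ has a gradient that is bounded in $L^2(\Pb)$, and
\[
\Delta\bar u_T+b\cdot\nabla\bar u_T+b=\frac{u(T)}T\to0\qquad\text{in }L^2(\Pb).
\]
Let $G_i$ be a weak limit point of the gradient of the $i$-th component of $\bar u_T$. For $\mu>0$ we test the equation with the Gaussian field $f_i:=(\mu-\Delta)^{-1}b_i$. In the limit we obtain
\begin{equation}\label{e:Vmu}
V_\mu:=\int\frac{\mathrm{tr}\,\mathsf C(\dif k)}{\mu+|k|^2}=\sum_i\E b_if_i=\sum_i\E\,G_i\cdot(\nabla f_i-f_ib).
\end{equation}
By assumption $V_\mu\to\infty$ as $\mu\to0$, and clearly $\|\nabla f_i\|_2^2\le V_\mu$.

\smallskip

We claim that every smooth bounded stationary field $\chi$ with $\nabla\chi\in L^2(\Pb)$ satisfies
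\begin{equation}\label{e:claim}
|\E f_i\,b\cdot\nabla\chi|=|\E\chi\,b\cdot\nabla f_i|
\le\min\Big\{\|\chi\|_\infty\|b\|_2V_\mu^{1/2},\ \sqrt2\,V_\mu\|\nabla\chi\|_2\Big\}.
\end{equation}
Only the second bound needs an argument. The field $b\cdot\nabla f_i=\nabla\cdot(f_ib)$ is centered and belongs to the second Wiener chaos. Its spectral measure is therefore at most twice the image under $(k,k')\mapsto k+k'$ of
\[
\big(k'\cdot\mathsf C(\dif k)k'\big)\,\frac{\mathrm{tr}\,\mathsf C(\dif k')}{(\mu+|k'|^2)^2}.
\]
We have $\mathsf C(\dif k)k=0$ and $|k\wedge k'|\le\min\{|k|,|k'|\}\,|k+k'|$. Hence
\[
k'\cdot\mathsf C(\dif k)k'\le|k+k'|^2\min\Big\{1,\frac{|k'|^2}{|k|^2}\Big\}\mathrm{tr}\,\mathsf C(\dif k)
\le|k+k'|^2\,\frac{\mu+|k'|^2}{\mu+|k|^2}\,\mathrm{tr}\,\mathsf C(\dif k),
\]
where the minimum is read as $1$ for $k=0$. Thus the integral of $|k|^{-2}$ against the spectral measure of $b\cdot\nabla f_i$ is at most $2V_\mu^2$. This proves \eqref{e:claim}.

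\smallskip

By Mazur's lemma, truncation and mollification, $G_i$ is a limit in $L^2(\Pb)$ of gradients of fields $\chi$ as above. The linear functionals $G\mapsto V_\mu^{-1}\E f_i\,b\cdot G$ are uniformly bounded on the closure of these gradients, by the second bound in \eqref{e:claim}. By the first bound, they tend to zero on a dense subset as $\mu\to0$. It follows that $\E f_i\,b\cdot G_i=o(V_\mu)$. Then \eqref{e:Vmu} reads $V_\mu=o(V_\mu)$, which is a contradiction. \qed

\end{document}
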